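\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\nr}{nr}

\title[Cubic hypersurfaces over real closed fields]{Stable irrationality of cubic hypersurfaces over real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a non-archimedean real closed field. In every dimension $n\geq 3$ that is not a power of $2$, we construct a smooth cubic hypersurface over $R$ whose real locus is non-empty and semi-algebraically connected, but which is not stably rational. For $n$ even it can be chosen geometrically rational. We also construct smooth intersections of two quadrics with these properties.
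\end{abstract}

\maketitle

\section{Introduction}\label{sect:Intro}

This article concerns the rationality problem for smooth complete intersections of small degree over a real closed field $R$. The basic invariant of such a variety $X$ is its \emph{real locus} $X(R)$. We call it \emph{connected} if it is non-empty and semi-algebraically connected \cite[\S 2.4]{BCR}. If $X$ is stably rational over $R$, then $X(R)$ is connected (\emph{cf.}~\cite[Theorem 3.4.12]{BCR}).

Does the converse hold? The following is known.
\begin{itemize}
\item A smooth quadric with a real point is rational.
\item A geometrically rational real surface with connected real locus is rational, by Comessatti's theorem \cite{Com}. This covers cubic surfaces and intersections of two quadrics in $\PP^4$.
\item For hypersurfaces of degree at least $4$ and for cubic threefolds, the converse fails over $\RR$ for a geometric reason: the very general complex member is not stably rational. See \cite{Sch}, \cite{Hot}, \cite{BBPZ} and their references for the former, and \cite{EGS} for the latter.
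\item An intersection of two quadrics in $\PP^5_{\RR}$ can have connected real locus without being rational \cite{HT}, \cite{BW}. In $\PP^6_{\RR}$, on the contrary, connectedness implies rationality, by a theorem of Hassett, Koll\'ar and Tschinkel \cite{HKT}. See \cite{JS} for an extension to certain varieties of linear spaces.
\end{itemize}

We study cubic hypersurfaces and intersections of two quadrics of arbitrary dimension. No geometric obstruction is available for them. Intersections of two quadrics of dimension at least $2$ are geometrically rational. Some smooth cubics are stably rational in each dimension at least $3$ \cite{TZ}, and to our knowledge no smooth complex cubic of dimension at least $4$ is known to be stably irrational. Colliot-Th\'el\`ene \cite{CT} gave stably irrational smooth cubics over various non-closed fields, but his real examples rely on a disconnected real locus.

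\bigskip
Our main result is that the converse fails for both families. A smooth projective variety $X$ over a field $k$ is \emph{universally $\CH_0$-trivial} if $\deg\colon\CH_0(X_L)\to\ZZ$ is an isomorphism for every field extension $L/k$.

\begin{thm}\label{main}
Let $R$ be a non-archimedean real closed field, and let $n\geq 3$ be an integer that is not a power of $2$.
\begin{enumerate}
\item There is a smooth cubic hypersurface $X\subset\PP^{n+1}_R$ with connected real locus that is not universally $\CH_0$-trivial. If $n$ is even, $X$ can be chosen to be rational over $R(\sqrt{-1})$.
\item There is a smooth complete intersection of two quadrics $Y\subset\PP^{n+2}_R$ with connected real locus that is not universally $\CH_0$-trivial.
\end{enumerate}
In particular, $X$ and $Y$ are neither stably rational nor retract rational over $R$.
\end{thm}

The last assertion follows from the others by \cite[Lemme 1.5]{CTP16}. The examples are explicit. Throughout the article we write
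\[
n=p+q,\qquad q=2^a,\qquad 1\leq p<q,
\]
which is possible exactly because $n$ is not a power of $2$. We put $|y|^2=y_1^2+\dots+y_p^2$ and $|z|^2=z_1^2+\dots+z_q^2$, and
\begin{equation}\label{eqn:F}
F=x_0\left(|y|^2+x_0^2+3x_0x_1+x_1^2\right)+x_1|z|^2 .
\end{equation}
For the first assertion of (1) one can take $X=\{F+\eps G=0\}$, where $G$ is the Fermat cubic form and $\eps\in R$ is any positive infinitesimal.

The closest earlier result is due to Benoist and Pirutka \cite[Theorem 1.1 and Remark 1.2]{BP}. Building on \cite{CTP24}, they found stably irrational threefolds with connected real locus over the field of real Puiseux series. One of them is birational to a singular cubic threefold.

\begin{rem}
For even $n$, part (1) of Theorem \ref{main} shows that Comessatti's theorem on cubic surfaces does not extend to geometrically rational smooth cubics over real closed fields. Part (2) shows that the criterion of Hassett--Koll\'ar--Tschinkel fails over such fields in the next even dimension, $n=6$. The hypothesis on $n$ cannot be removed from part (2): see Proposition \ref{prop:Sharp}.
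\end{rem}

\bigskip
The obstruction behind Theorem \ref{main} is a class in the \emph{unramified cohomology} (\emph{cf.}~\S\ref{sect:Hnr}) of the singular cubic $\{F=0\}$. It vanishes at all real points, and its degree grows like $\log_2 n$. It also has consequences over the field of real numbers. Fix a cubic form $G$ with real algebraic coefficients that defines a smooth hypersurface, and put $X_e=\{F+eG=0\}\subset\PP^{n+1}_{\RR}$ for $e\in\RR$.

\begin{thm}\label{main2}
Let $n\geq 3$ be an integer that is not a power of $2$.
\begin{enumerate}
\item The cubic $X_0$ is smooth at all its real points, and $X_0(\RR)$ is connected. The symbol
\[
\alpha=(-1,\dots,-1,-x_1/x_0)\in H^{a+1}\left(\RR(X_0),\ZZ/2\right)
\]
is unramified over $\RR$ and does not come from $H^{a+1}(\RR,\ZZ/2)$. In particular $X_0$ is not stably rational over $\RR$.
\item For every integer $\delta$ there is $e_\delta>0$ with the following property. For $0<e<e_\delta$, the cubic $X_e$ is smooth with connected real locus, and there is no birational map $X_e\times\Aff^m\dashrightarrow\Aff^{n+m}$ over $\RR$, with $m\leq\delta$, such that the map and its inverse are given in affine coordinates by quotients of polynomials of degree at most $\delta$.
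\end{enumerate}
\end{thm}

For $n=3$, the class $\alpha$ is a variant of the Brauer class of Colliot-Th\'el\`ene and Pirutka \cite[Proposition 13.1]{CTP24}. Part (2) is modelled on \cite[\S 1.2]{BP}. The use of Pfister forms to produce unramified classes goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. We use the specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP16}, with two later refinements. Following Schreieder \cite{Sch}, we work with a subform of a Pfister form and a class that vanishes on the boundary. Following Lange and Schreieder \cite{LS}, we specialize only to an affine open subset.

\begin{rem}
Two cases are not decided here. The first is that of cubics of dimension $4,8,16,\dots$. The second is that of smooth cubics over $\RR$ itself. The proof of Theorem \ref{main} needs an infinitesimal parameter, and Theorem \ref{main2}(2) does not exclude that each $X_e$ is stably rational.
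\end{rem}

\bigskip
The article is organized as follows. In \S\ref{sect:Hnr} we study the class $\alpha$ on an affine variety $V$. In \S\ref{sect:Prepa} we show how connectedness and the obstruction given by $\alpha$ pass to an infinitesimal deformation. Parts (1) and (2) of Theorem \ref{main} are proved in \S\ref{sect:Cubic} and \S\ref{sect:Quadrics}, and Theorem \ref{main2} is proved in \S\ref{sect:Reals}.

\section{Unramified cohomology}\label{sect:Hnr}

\subsection{Background}
All fields have characteristic $0$, and all valuations are trivial on $\QQ$. We write $H^j(K)$ for the Galois cohomology group $H^j(K,\ZZ/2)$. For $b_1,\dots,b_j\in K^*$, the cup product of their Kummer classes is the \emph{symbol} $(b_1,\dots,b_j)\in H^j(K)$.

A discrete valuation $v$ of $K$, with ring $\cO_v$ and residue field $\kappa(v)$, gives a residue map $\partial_v\colon H^{j+1}(K)\to H^{j}(\kappa(v))$. It factors through the cohomology of the completion of $K$. For units $b_1,\dots,b_j$ and $f\in K^*$, one has
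\begin{equation}\label{eqn:Residue}
\partial_v(b_1,\dots,b_j,f)=v(f)\,(\bar b_1,\dots,\bar b_j).
\end{equation}
If $K$ is a function field over $k$, a class is \emph{unramified over $k$} if it is killed by $\partial_v$ for every discrete valuation $v$ trivial on $k$. If $K$ is stably rational over $k$, every unramified class comes from $k$ \cite[Proposition 1.2]{CTO}.

We need the reciprocity law \cite[Proposition 2.2]{Rost}. For a regular proper integral curve $C$ over a field $k$ and $\beta\in H^{j+1}(k(C))$, it states that
\begin{equation}\label{eqn:Reciprocity}
\sum_{c\in C}\cores_{k(c)/k}(\partial_c\beta)=0\quad\text{in }H^j(k),
\end{equation}
where $c$ runs over the closed points.

The \emph{Pfister form} attached to $b_1,\dots,b_j$ is $\langle1,-b_1\rangle\otimes\dots\otimes\langle1,-b_j\rangle$. We use the following facts.

\begin{prop}\label{prop:Pfister}
Let $\pi$ be the Pfister form attached to $b_1,\dots,b_j\in K^*$.
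\begin{enumerate}
\item The form $\pi$ is isotropic if and only if it is hyperbolic, if and only if $(b_1,\dots,b_j)=0$.
\item Assume that $\pi$ is anisotropic. Let $\varphi$ be a non-degenerate form of dimension at least $3$ that represents $1$. If $\pi$ becomes isotropic over the function field of the quadric $\{\varphi=0\}$, then $\varphi$ is isometric to a subform of $\pi$.
\end{enumerate}
\end{prop}

For (1), see \cite[Theorem X.1.7]{Lam} and \cite[Theorem 3.2]{EL}, combined with Voevodsky's theorem \cite{Voe}. Part (2) is the Cassels--Pfister subform theorem \cite[Theorem X.4.5]{Lam}.

\subsection{A class that vanishes at infinity}\label{subsect:Class}
Put
\[
g(x)=x^2+3x+1=(1+x)^2+x .
\]
This polynomial has two distinct negative roots, and $g(-1)=-1$. Let $V$ be the affine variety over $\QQ$ defined by
\begin{equation}\label{eqn:V}
|y|^2+x|z|^2+g(x)=0,\qquad x\neq0,
\end{equation}
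in the coordinates $(x,y,z)\in\Aff^1\times\Aff^p\times\Aff^q$. It is geometrically integral of dimension $n$. It is smooth, since a singular point would satisfy $y=z=0$ and $g(x)=g'(x)=0$.

For a field $K$ and a point $P=(x,y,z)\in V(K)$, we set
\[
\alpha(P)=(\underbrace{-1,\dots,-1}_{a},-x)\in H^{a+1}(K).
\]
Since $q=2^a$, the corresponding Pfister form is
\[
\pi=q\langle1\rangle\perp q\langle x\rangle,
\]
where $q\langle b\rangle$ denotes the orthogonal sum of $q$ copies of $\langle b\rangle$. The variety $V$ has the rational point $o=(-1,(1,0,\dots,0),0)$, and $\alpha(o)=0$.

We first show that $\alpha$ vanishes near the boundary of $V$.

\begin{lem}\label{lem:Boundary}
Let $K$ be a field that is complete for a discrete valuation $v$, and let $P\in V(K)$. If $\alpha(P)\neq0$, then $P\in V(\cO_v)$.
\end{lem}
\begin{proof}
If a form $\langle c_1,\dots,c_m\rangle$ is anisotropic over $K$, then for all $w\in K^m$
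\begin{equation}\label{eqn:Min}
v\Big(\sum_j c_jw_j^2\Big)=\min_j v(c_jw_j^2).
\end{equation}
Indeed, suppose that the minimum is attained for $j=1$ and that the sum has larger valuation. Then $-(c_1w_1^2)^{-1}\sum_{j>1}c_jw_j^2$ is a unit with residue $1$. It is a square by Hensel's lemma, so the form is isotropic.

By Proposition \ref{prop:Pfister}(1), $\pi$ is anisotropic over $K$. As $p+1\leq q$, so is its subform $(p+1)\langle1\rangle\perp q\langle x\rangle$. Equation \eqref{eqn:V} reads
\[
|y|^2+(1+x)^2+x|z|^2=-x .
\]
Thus \eqref{eqn:Min} gives, for all $j$ and $l$,
\[
2v(y_j)\geq v(x),\qquad 2v(1+x)\geq v(x),\qquad v(z_l)\geq0 .
\]
If $v(x)>0$, then $2v(1+x)=0<v(x)$. If $v(x)<0$, then $2v(1+x)=2v(x)<v(x)$. Hence $v(x)=0$, and all the $y_j$ and $z_l$ are integral.
\end{proof}

\begin{prop}\label{prop:Pairing}
For every field $k$, the rule $P\mapsto\cores_{k(P)/k}\alpha(P)$ on closed points induces a homomorphism
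\[
\ev\colon\CH_0(V_k)\to H^{a+1}(k).
\]
\end{prop}
\begin{proof}
Let $Z\subset V_k$ be a closed integral curve and $f\in k(Z)^*$. Let $C^\circ$ be the normalization of $Z$, and $C$ its regular compactification. The generic point of $Z$ is a point $P\in V(k(C))$. For a closed point $c\in C$, one has $P\in V(\cO_{C,c})$ if and only if $c\in C^\circ$. Put $\beta=\alpha(P)\cup(f)$.

If $c\notin C^\circ$, then $\alpha(P)$ vanishes over the completion at $c$ by Lemma \ref{lem:Boundary}, so $\partial_c\beta=0$. If $c\in C^\circ$, then $x$ is a unit at $c$, and \eqref{eqn:Residue} gives $\partial_c\beta=v_c(f)\,\alpha(P_c)$, where $P_c\in V(k(c))$ is the reduction of $P$. By transitivity of corestriction, the left-hand side of \eqref{eqn:Reciprocity} is therefore the image of the zero-cycle $\operatorname{div}(f)$ on $V_k$. So this image is zero.
\end{proof}

From now on $E=\RR(V)$, and $\eta\in V(E)$ is the generic point.

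\begin{lem}\label{lem:Nonzero}
The class $\alpha(\eta)\in H^{a+1}(E)$ is non-zero.
\end{lem}
\begin{proof}
The field $E$ is the function field of the projective quadric over $\RR(x)$ defined by
\[
\varphi=p\langle1\rangle\perp q\langle x\rangle\perp\langle g(x)\rangle .
\]
The form $\varphi$ represents $1$ because $p\geq1$. The form $\pi$ is anisotropic over $\RR(x)$, being positive definite for an ordering with $x>0$. If $\alpha(\eta)=0$, then $\varphi$ is a subform of $\pi$ by Proposition \ref{prop:Pfister}. By Witt cancellation, $\langle g(x)\rangle$ is then a subform of $(q-p)\langle1\rangle$. So $g$ is a sum of squares in $\RR(x)$. This is absurd, as $g$ is negative near $-1$.
\end{proof}

\begin{cor}\label{cor:Cycle}
The classes of $\eta$ and $o$ in $\CH_0(V_E)$ are distinct.
\end{cor}
\begin{proof}
We have $\ev(\eta)=\alpha(\eta)\neq0$ and $\ev(o)=0$.
\end{proof}

\section{Preparing the proof}\label{sect:Prepa}

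Let $R$ be a non-archimedean real closed field. Fix $\eps\in R$ such that $0<\eps<1/m$ for all integers $m\geq1$. Let $R_0$ be the field of real algebraic numbers, which is a subfield of both $R$ and $\RR$. The element $\eps$ is transcendental over $R_0$.

In this section $\cX\subset\PP^N\times\Aff^1$ is a closed subscheme defined over $R_0$. We write $\cX_e$ for its fibre over a point $e$ of $\Aff^1$. In particular $\cX_\eps$ is a projective scheme over $R$.

\subsection{Connectedness of the real locus}

\begin{prop}\label{prop:Connected}
Assume that $\cX\to\Aff^1$ is smooth at every point of $\cX_0(\RR)$, and that $\cX_0(\RR)$ is connected. Then $\cX_e(\RR)$ is connected for all real $e$ close to $0$, and $\cX_\eps(R)$ is connected.
\end{prop}
\begin{proof}
The map $\cX(\RR)\to\RR$ is proper. By hypothesis it is therefore a submersion of manifolds over a neighbourhood of $0$. The first assertion follows from Ehresmann's theorem.

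By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, the map $\cX(R_0)\to R_0$ is semi-algebraically trivial over some interval $(0,e_0)$ with $e_0\in R_0$. Let $S$ be its fibre. The trivialization extends to every real closed extension of $R_0$, and such an extension preserves the number of semi-algebraically connected components \cite[\S 5.3]{BCR}. Extending to $\RR$ shows that $S$ is connected. Extending to $R$ shows that $\cX_\eps(R)$ is connected, since $0<\eps<e_0$.
\end{proof}

In our two applications, $V(\RR)$ will be dense in $\cX_0(\RR)$.

\begin{lem}\label{lem:VConnected}
The space $V(\RR)$ is connected.
\end{lem}
\begin{proof}
Since $g(x)>0$ for $x>0$, every real point of $V$ has $x<0$. Put
\[
\Omega=\left\{(x,y)\in\RR\times\RR^p\ :\ x<0,\ \ |y|^2+g(x)\geq0\right\}.
\]
This is the half-space $\{x<0\}$ minus the open ball of centre $(-3/2,0)$ and radius $\sqrt5/2$. The closure of the ball lies in the half-space, and $p+1\geq2$, so $\Omega$ is connected. The unit sphere $S^{q-1}$ is connected because $q\geq2$. Now $V(\RR)$ is the image of $\Omega\times S^{q-1}$ under the continuous map
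\[
(x,y,u)\longmapsto\Big(x,\ y,\ \sqrt{-(|y|^2+g(x))/x}\cdot u\Big). \qedhere
\]
\end{proof}

\subsection{Specialization of zero-cycles}
The next lemma lets us replace $R$ by a field of Puiseux series.

\begin{lem}\label{lem:Descent}
Let $R_1\subset R$ be a real closed subfield, and $W$ a smooth projective variety over $R_1$. If $W_R$ is universally $\CH_0$-trivial, then $\deg\colon\CH_0(W_L)\to\ZZ$ is injective for every field extension $L/R_1$.
\end{lem}
\begin{proof}
The field $R_1$ is algebraically closed in $R$, so $L\otimes_{R_1}R$ is a domain. Let $L'$ be its fraction field. Let $\zeta\in\CH_0(W_L)$ have degree $0$. Since $L'$ contains $R$, the class $\zeta$ vanishes over $L'$. Hence it vanishes over $L(B)$ for some smooth geometrically integral affine $R_1$-variety $B$ with $R_1(B)\subset R$.

By the Artin--Lang theorem \cite[Theorem 4.1.2]{BCR}, $B$ has an $R_1$-point. Choose a regular system of parameters of $B_L$ at this point. Specializing successively along these parameters \cite[\S 20.3]{Ful} gives a retraction of $\CH_0(W_L)\to\CH_0(W_{L(B)})$. Thus $\zeta=0$.
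\end{proof}

\begin{prop}\label{prop:Specialization}
Assume that $\cX_\eps$ is a smooth variety. Assume also that there is an open subscheme $\cU\subset\cX$ such that $\cU_0\cong V_{R_0}$ and $\cU\to\Aff^1$ is smooth along $\cU_0$. Then $\cX_\eps$ is not universally $\CH_0$-trivial.
\end{prop}
\begin{proof}
Let $t$ be the coordinate of $\Aff^1$. By Hensel's lemma, the points $\eta,o\in\cU_0(E)$ lift to sections $\tilde\eta,\tilde o$ of $\cU$ over $E[[t]]$.

Let $R_1$ be the real closure of $R_0(\eps)$ in $R$. The variety $\cX_\eps$ is defined over $R_1$. The assignment $\eps\mapsto t$ is an order-preserving embedding of $R_0(\eps)$ into the real closed field $\bigcup_m\RR((t^{1/m}))$. It therefore extends to $R_1$, and makes
\[
L=\bigcup_{m\geq1}E((t^{1/m}))
\]
an extension of $R_1$.

Suppose that $\cX_\eps$ is universally $\CH_0$-trivial over $R$. By Lemma \ref{lem:Descent}, the two $L$-points defined by $\tilde\eta$ and $\tilde o$ are rationally equivalent on $\cX\times_{\Aff^1}\operatorname{Spec}L$. They are then already equivalent over $E((s))$, where $s=t^{1/m}$ for some $m$. We restrict this equivalence to $\cU$. The scheme $\cU\times_{\Aff^1}\operatorname{Spec}E[[s]]$ has a specialization homomorphism \cite[\S 20.3]{Ful}
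\[
\CH_0\left(\cU\times_{\Aff^1}\operatorname{Spec}E((s))\right)\longrightarrow\CH_0(V_E),
\]
whose construction does not require properness. It sends the generic point of a section to its closed point. Hence $\eta=o$ in $\CH_0(V_E)$, contrary to Corollary \ref{cor:Cycle}.
\end{proof}

\section{Proof for cubic hypersurfaces}\label{sect:Cubic}

In this section we prove Theorem \ref{main}(1). Let $F$ be the form \eqref{eqn:F}. Let $G$ be a cubic form over $R_0$ in the same $n+2$ variables, defining a smooth hypersurface. We consider
\[
\cX=\{F+tG=0\}\subset\PP^{n+1}\times\Aff^1,\qquad \cU=\cX\cap\{x_0x_1\neq0\}.
\]
Setting $x_0=1$ and $x_1=x$ identifies $\cU_0$ with $V_{R_0}$.

\begin{lem}\label{lem:CubicReal}
The hypersurface $\{F=0\}$ has no real singular point, and its real locus is connected.
\end{lem}
\begin{proof}
At a singular point, the vanishing of the partial derivatives gives
\[
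x_0y=0,\qquad x_1z=0,\qquad |y|^2+3x_0^2+6x_0x_1+x_1^2=0,\qquad 3x_0^2+2x_0x_1+|z|^2=0 .
\]
Suppose that the point is real. If $x_0=0$, the last two equations force all coordinates to vanish. If $x_0\neq0$ and $x_1=0$, the third equation fails. If $x_0x_1\neq0$, the point lies on $V$, which is smooth.

The real locus is therefore a manifold of pure dimension $n$. It meets $\{x_0x_1=0\}$ in an algebraic set of dimension at most $n-1$. So $V(\RR)$ is dense in it, and we conclude by Lemma \ref{lem:VConnected}.
\end{proof}

\begin{prop}\label{prop:Cubic}
The cubic $X=\{F+\eps G=0\}\subset\PP^{n+1}_R$ is smooth, has connected real locus, and is not universally $\CH_0$-trivial.
\end{prop}
\begin{proof}
Since $\{G=0\}$ is smooth, only finitely many members of the pencil are singular, and their parameters are algebraic over $R_0$. As $\eps$ is transcendental, $X$ is smooth. By the Jacobian criterion, $\cX\to\Aff^1$ is smooth at every smooth point of $\{F=0\}$. This applies to the points of $\cU_0$ and, by Lemma \ref{lem:CubicReal}, to all real points of $\cX_0$. So Propositions \ref{prop:Connected} and \ref{prop:Specialization} apply.
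\end{proof}

It remains to choose $G$ suitably when $n$ is even. We write $i=\sqrt{-1}$.

\begin{prop}\label{prop:GeomRational}
If $n$ is even, one can choose $G$ so that $X_{R(i)}$ is rational.
\end{prop}
\begin{proof}
Both $p$ and $q$ are even. Write $q-p=2r$. Let $\lambda,\lambda'<0$ be the two roots of $g$, and put $\mu=\sqrt{-\lambda}$ and $\mu'=\sqrt{-\lambda'}$. These numbers lie in $R_0$, and $\mu\neq\mu'$. Define new linear coordinates $u_j,u'_j$ $(0\leq j\leq p)$ and $w_l,w'_l$ $(1\leq l\leq r)$ by
\begin{gather*}
(x_0,x_1)=u_0\,(1,\lambda)+u_0'\,(1,\lambda'),\qquad
(y_j,z_j)=u_j\,(\mu,1)+u_j'\,(\mu',1)\quad(1\leq j\leq p),\\
w_l=z_{p+2l-1}+i\,z_{p+2l},\qquad w'_l=z_{p+2l-1}-i\,z_{p+2l}.
\end{gather*}
The linear subspaces $\Pi=\{u'=0,\ w'=0\}$ and $\Pi'=\{u=0,\ w=0\}$ of $\PP^{n+1}$ are defined over $R_0(i)$. They are disjoint, of dimension $p+r=n/2$.

On $\Pi$ we have $x_1=\lambda x_0$, so that $x_0^2+3x_0x_1+x_1^2=0$ and
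\[
F=x_0\left(|y|^2+\lambda|z|^2\right)=x_0\Big((\mu^2+\lambda)\sum_{j=1}^pu_j^2+\lambda\sum_{l=1}^rw_lw_l'\Big)=0 .
\]
In the same way $F$ vanishes on $\Pi'$. Now take
\[
G=\sum_{j=0}^pu_ju_j'(u_j+u_j')+\sum_{l=1}^rw_lw_l'(w_l+w_l').
\]
This form has coefficients in $R_0$ in the original coordinates. It is a sum of binary cubics with distinct roots in separate variables, so it defines a smooth hypersurface. It vanishes on $\Pi$ and on $\Pi'$.

The smooth cubic $X_{R(i)}$ thus contains two disjoint linear spaces of dimension $n/2$. It is classical that such a cubic is rational: taking the third point of $X$ on the line joining a point of $\Pi$ to a point of $\Pi'$ gives a birational map $\Pi\times\Pi'\dashrightarrow X_{R(i)}$ (\emph{cf.}~\cite[Chapter 1, \S 5]{Huy}).
\end{proof}

Propositions \ref{prop:Cubic} and \ref{prop:GeomRational} together give part (1) of Theorem \ref{main}. \qed

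\section{Proof for intersections of two quadrics}\label{sect:Quadrics}

To prove Theorem \ref{main}(2), we compactify $V$ in another way. In $\PP^{n+2}$, with coordinates $(x_0,x_1,x_2,y,z)$, put
\[
Q_1=|z|^2-x_0x_2,\qquad Q_2=|y|^2+x_1x_2+x_0^2+3x_0x_1+x_1^2,
\]
and let $Y_0=\{Q_1=Q_2=0\}$. On the chart $x_0=1$, the first equation eliminates $x_2$. This identifies $Y_0\cap\{x_0x_1\neq0\}$ with $V$, and shows that $dQ_1$ and $dQ_2$ are independent along this open subset.

\begin{lem}\label{lem:QuadricsReal}
The differentials $dQ_1$ and $dQ_2$ are independent at every real point of $Y_0$, and $Y_0(\RR)$ is connected.
\end{lem}
\begin{proof}
Consider a real point outside $V$. If $x_1=0$, then $Q_2=|y|^2+x_0^2$. So $x_0=0$ in every case. The equations become $z=0$ and $|y|^2+x_1x_2+x_1^2=0$, and they imply $x_2\neq0$. At such a point
\[
dQ_1=-x_2\,dx_0,\qquad dQ_2=3x_1\,dx_0+(x_2+2x_1)\,dx_1+x_1\,dx_2+2\sum_jy_j\,dy_j .
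\]
The coefficients of $dx_1$ and $dx_2$ in $dQ_2$ do not both vanish, so the two differentials are independent.

Thus $Y_0(\RR)$ is a manifold of pure dimension $n$. The complement of $V(\RR)$ in it is a real quadric of dimension $p<n$. So $V(\RR)$ is dense, and we conclude by Lemma \ref{lem:VConnected}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Choose quadratic forms $G_1,G_2$ over $\QQ$ that define a smooth complete intersection in $\PP^{n+2}$. Put
\[
\cX=\{Q_1+tG_1=Q_2+tG_2=0\},\qquad\cU=\cX\cap\{x_0x_1\neq0\}.
\]
Being a smooth complete intersection is an open condition, which holds at $t=\infty$. It therefore holds for $Y=\cX_\eps$, because $\eps$ is transcendental. By the Jacobian criterion and Lemma \ref{lem:QuadricsReal}, the morphism $\cX\to\Aff^1$ is smooth along $\cU_0\cong V_{R_0}$ and at all real points of $\cX_0=Y_0$. Hence $Y(R)$ is connected by Proposition \ref{prop:Connected}, and $Y$ is not universally $\CH_0$-trivial by Proposition \ref{prop:Specialization}.
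\end{proof}

As a complement, we check that the hypothesis on $n$ is necessary.

\begin{prop}\label{prop:Sharp}
Let $k$ be any real closed field and let $n\geq2$ be a power of $2$. A smooth complete intersection of two quadrics $Y\subset\PP^{n+2}_k$ with connected real locus is stably rational.
\end{prop}
\begin{proof}
We use Witt's theorem (\cite{Witt}, \emph{cf.}~\cite{ELP}): a quadratic form of dimension at least $3$ over $k(t)$ that is indefinite for every ordering is isotropic.

Since $Y(k)\neq\emptyset$, the field $k(Y)$ is the function field of a smooth quadric $\{\varphi=0\}$ over $k(t)$, with $\dim\varphi=n+1$ (\cite[Theorem 3.2]{CTSSD}, \emph{cf.}~\cite{JS}). We scale $\varphi$ so that it represents $1$. Let $Y'\to\PP^1_k$ be a smooth projective model of this quadric. Its real locus is connected \cite[Theorem 3.4.12]{BCR} and Zariski dense. So the image of $Y'(k)$ is either $\PP^1(k)$ or a closed arc with two distinct endpoints.

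In the first case $\varphi$ is indefinite for every ordering. It is then isotropic, and $Y$ is rational. In the second case, choose $t$ so that the arc is $\{t\leq0\}\cup\{\infty\}$. Then $\varphi$ has signature $n+1$ for the orderings with $t>0$. For the other orderings its signature has absolute value at most $n-1$.

The Pfister form $\rho=n\langle1\rangle\perp n\langle t\rangle$ has signature $2n$ if $t>0$, and $0$ otherwise. So all signatures of $\rho\perp-\varphi$ have absolute value at most $n-1$. The anisotropic part of this form has odd dimension, hence dimension at most $n-1$ by Witt's theorem. The Witt index of $\rho\perp-\varphi$ is therefore at least $n+1$. By Witt cancellation, $\varphi$ is a subform of $\rho$.

Now $\varphi$ and $\varphi'=n\langle1\rangle\perp\langle t\rangle$ are both subforms of $\rho$ of more than half its dimension. Over any extension of $k(t)$, each is isotropic if and only if $\rho$ is. So each of the two quadrics has a point over the function field of the other, and they are stably birational over $k(t)$. The function field of $\{\varphi'=0\}$ is rational over $k$, as one sees by solving for $t$.
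\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sect:Reals}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
The assertions on the real locus are Lemma \ref{lem:CubicReal}. We have $\RR(X_0)=E$ and $\alpha=\alpha(\eta)$. Let $v$ be a discrete valuation of $E$ that is trivial on $\RR$. By Lemma \ref{lem:Boundary}, either $\alpha$ vanishes over the completion of $E$, or $x$ is a unit for $v$. In both cases $\partial_v\alpha=0$. So $\alpha$ is unramified.

The only non-zero element of $H^{a+1}(\RR)$ is $(-1,\dots,-1)$, and it remains non-zero over every real closed extension of $\RR$. The field $E$ is formally real, because $V$ is smooth with a real point. By \eqref{eqn:V}, $x$ is negative for every ordering of $E$, so $\alpha$ vanishes over every real closure of $E$. Since $\alpha\neq0$ by Lemma \ref{lem:Nonzero}, it does not come from $\RR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
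For small $e>0$ the cubic $X_e$ is smooth, and its real locus is connected by Proposition \ref{prop:Connected}.

For an element $e$ of a real closed field $k\supset R_0$, consider the following condition: the cubic $\{F+eG=0\}$ is smooth and admits, over $k$, a birational map as in the statement. The polynomials involved have a bounded number of coefficients. The requirement that they define mutually inverse rational maps can be tested on points with coordinates in $k(\sqrt{-1})$. So the condition is expressed by a first-order formula in $e$ with parameters in $R_0$, independent of $k$.

The real numbers that satisfy it form a semi-algebraic set. If this set contained arbitrarily small positive numbers, it would contain an interval $(0,e_0)$ with $e_0\in\QQ_{>0}$. By the Tarski--Seidenberg principle \cite[Proposition 5.2.3]{BCR}, the condition would then hold for $\eps\in R$. The cubic $\{F+\eps G=0\}$ would be stably rational over $R$, contrary to Proposition \ref{prop:Cubic}.
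\end{proof}

\end{document}
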